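\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\title{Reduced Gorenstein models of smooth varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\defn}[1]{{\bf #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
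\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
A smooth projective variety over a discretely valued field is expected to
acquire a semistable model after a finite extension of the field. In positive
residue characteristic this is open in general. It is known that the special
fiber can be made reduced, and, by a different construction, that it can be
made Cohen--Macaulay.

We prove that it can be made \emph{reduced and Gorenstein} at once, in every
dimension and characteristic. The generic fiber is left unchanged, and the new
model can be taken to dominate any given one. In particular, after a finite
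extension, a smooth projective variety over a number field has a flat
projective integral model all of whose fibers are reduced and Gorenstein.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Take a smooth, projectively normal variety $X$ over an algebraically closed
field $k$, with homogeneous coordinate ring $A$, and a general linear form
$h\in A$. The family
$$ \Proj\ (A\otimes_k k[[t]])[z]/(h-tz) $$
has $X_{k((t))}$ as its generic fiber, and a cone over the hyperplane section
as its special fiber. This cone is reduced, so base change and normalization
have no effect on it. It can still be quite singular. If $X$ is a twisted
cubic, it consists of three concurrent lines not lying in a plane, and is not
Gorenstein. If $X$ is an abelian surface, it has depth $1$ at the vertex. In
both cases there is an easy cure, since blowing up the vertex makes the family
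semistable.

The semistable reduction conjecture predicts such a cure, after a finite base
change, for every one-parameter family with smooth generic fiber. Two of its
basic consequences can be asked for separately.
\begin{enumerate}
\item Can the special fiber be made reduced and Cohen--Macaulay at the same
time, without changing the generic fiber?
\item Can the relative canonical sheaf also be made invertible, so that the
special fiber is reduced and Gorenstein?
\end{enumerate}

We show that the answer to both is yes. The earlier results that we know of
are of three kinds.
\begin{enumerate}
\item Semistable models exist for curves \cite{DM} and in residue
characteristic $0$ \cite{KKMS}. They exist in general once the generic fiber
is replaced by an alteration \cite{dJ96}.
\item By the reduced fiber theorem \cite{Epp,BLR95}, a base change followed by
normalization makes the special fiber reduced. As the examples above show,
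this says little about its singularities.
\item Extending work of Faltings \cite{Fa} and Kawasaki \cite{Ka},
\v Cesnavi\v cius \cite{Ce} constructed Cohen--Macaulay models with a given
generic fiber. Their special fibers need not be reduced. Birational models
that are both normal and Cohen--Macaulay were constructed by Brodmann
\cite{Br} in special cases, and recently by MacBrough \cite{Mac} in all
dimensions.
\end{enumerate}
One cannot simply apply (2) after (3), because the normalization of a
Cohen--Macaulay scheme need not be Cohen--Macaulay. Neither of the two makes
the canonical sheaf invertible.

\begin{definition}
Let $R$ be a discrete valuation ring (DVR) with fraction field $K$, and let
$X$ be a smooth projective $K$-scheme. A \defn{model} of $X$ is a flat
projective $R$-scheme $\cX$ with generic fiber $X$. We write $\cX_0$ for the
special fiber.

A \defn{modification} of $\cX$ is a morphism of models $\cY\to\cX$, equal to
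the identity on $X$, which has a relatively ample Cartier divisor supported in
$\cY_0$. It is \defn{centered in} a closed set $Z\subset\cX_0$ if it is an
isomorphism over $\cX\setminus Z$ and the divisor can be taken to lie over
$Z$.
\end{definition}

Normalizations are modifications, as are blow-ups of subschemes supported in
the special fiber. So are compositions and base changes of modifications.

\begin{theorem}\label{thm:main}
Let $R$ be any DVR, and $\cX$ a model of a smooth projective $K$-scheme. Then
there are a finite extension $K'/K$, a DVR $R'$ of $K'$ dominating $R$, and a
modification $\cY\to\cX\otimes_RR'$ whose special fiber $\cY_0$ is
geometrically reduced and Gorenstein.
\end{theorem}

In particular $\cY$ is normal and Gorenstein, and stays so under any further
extension of DVRs.

\begin{corollary}\label{cor:global}
Let $O$ be a Dedekind domain with fraction field $K$, and $\cX$ a flat
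projective $O$-scheme with smooth generic fiber. Then there are a finite
extension $K'/K$, in which $O$ has integral closure $O'$, and a projective
morphism $\cY\to\cX\otimes_OO'$, an isomorphism on generic fibers, such that
$\cY$ is flat over $O'$ with geometrically reduced Gorenstein fibers.
\end{corollary}

The proof deals with the canonical sheaf first and with depth last, and keeps
the special fiber reduced from one step to the next.

In Section \ref{sec:two} we treat a single point of codimension two, using
semistable reduction for curves and the structure of Abhyankar valuations.
This cannot just be repeated, since each blow-up may create new points of
codimension two over points of higher codimension. In Section \ref{sec:cone}
we get around the problem by degenerating the fiber over such a point to a
cone over a general surface section. Everything we do not control then lies in
the vertex of the cone, which has codimension at least three.

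The other two steps need no base change. They blow up general pencils, chosen
so that no new divisor appears over the locus being repaired. In Section
\ref{sec:pencils} one such pencil makes the canonical sheaf invertible. In
Section \ref{sec:depth} at most $\dim X-1$ further pencils make the model
Cohen--Macaulay. Section \ref{sec:proof} assembles the proof, and Section
\ref{sec:further} discusses what is left open.

\begin{remark}
Several of the ideas are borrowed. Viewing a model as a quotient of a
semistable curve is de Jong's method \cite{dJ96,dJ97}, and the affine blow-ups
of Section \ref{sec:cone} are dilatations like those of N\'eron smoothening
\cite[Ch.~3]{BLR90}. Improving depth by blowing up elements that annihilate
local cohomology goes back to \cite{Fa}. Choosing the center generally, so as
to keep normality, is the idea of \cite{Br}, on which \cite{Mac} builds.
Taking a high power of the equation of a fiber as one of the elements appears
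in \cite{Ce}. We do not use the Macaulayfication theorems of these papers,
since we also have to control the special fiber and the canonical sheaf.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Saturated models}
\label{sec:saturated}

\begin{assumption}\label{assume}
Until Section \ref{sec:proof}, the ring $R$ is complete, its residue field $k$
is algebraically closed, and $X$ is geometrically connected of dimension
$n\ge1$.
\end{assumption}

Fix an algebraic closure $\ol K$, with valuation ring $\ol R$ and valuation
$\val:\ol K^*\to\mathbb Q$. A \defn{base change} replaces $R$ by its integral
closure in a finite extension of $K$ inside $\ol K$. It preserves Assumption
\ref{assume} and the field $k$. We keep the same names for all objects after a
base change, except that $t$ always denotes a uniformizer of the current base.

For a point $y$ of a projective $R$-scheme, put $\delta(y)=\dim\ol{\{y\}}$. If
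$y$ is in the special fiber, this is $\trdeg k(y)/k$. On a model, $y$ has
codimension $n+1-\delta(y)$. An element of a finite free $R$-module is
\defn{general} if it is general both modulo $t$ and over $K$. Such elements
exist because each residue class is Zariski dense over $K$.

Call a model \defn{saturated} if its special fiber is reduced.

\begin{lemma}\label{lem:saturated}
\begin{enumerate}
\item A saturated model is normal, and is smooth over $R$ outside a closed
subset of its special fiber of dimension $\le n-1$. Its base changes are
saturated, with the same special fiber.
\item A normal model with generically reduced special fiber is saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
As $X$ is smooth, $\cX$ is $S2$ exactly when $\cX_0$ is $S1$. As $k$ is
perfect, $\cX_0$ is generically reduced exactly when it is generically smooth.
Now use Serre's criteria (cf.\ \cite[\S2]{AK}).
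\end{proof}

\begin{theorem}[{Reduced fiber theorem, \cite{BLR95},
\cite[Tag 09IL]{Stacks}}]
After a suitable base change, the normalization of a given model is saturated.
\end{theorem}

We call this process \defn{saturation}. It does not affect an open set whose
special fiber is already reduced.

The \defn{canonical sheaf} $\omega_\cX$ of a saturated model is the reflexive
sheaf that extends $\Omega^n_{\cX/R}$ from the smooth locus. Call a point
\defn{good} if $\omega_\cX$ is invertible there, and \defn{bad} otherwise. The
bad points form a closed subset of $\cX_0$, of codimension $\ge2$ in $\cX$,
which is unchanged by base change. The model is Gorenstein at a point exactly
when that point is good and Cohen--Macaulay. At points of codimension $\le2$
the second condition follows from normality.

\begin{definition}
A model is \defn{prepared} if $\omega_X$ extends to a line bundle on it.
\end{definition}

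\begin{lemma}\label{lem:prepared}
\begin{enumerate}
\item Every model has a prepared modification, and every modification of a
prepared model is prepared.
\item On a prepared saturated model, a point lying on only one irreducible
component of the special fiber is good.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $\omega_X$ to a coherent sheaf and blow up its first Fitting ideal.
The pullback of the sheaf, modulo torsion, is invertible \cite[5.4]{RG}. The
second statement is clear.

(2) If $M$ extends $\omega_X$, then $\omega_\cX=M(D)$ for a Weil divisor $D$
supported in $\cX_0$. Near the given point, $D$ is the divisor of a power of
$t$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Points of codimension two}
\label{sec:two}

This section proves the following.

\begin{proposition}\label{prop:two}
Let $\cX$ be a prepared saturated model, and $x\in\cX_0$ a point of
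codimension $2$ in $\cX$. After a base change, there is a saturated
modification centered in $\ol{\{x\}}$ all of whose points over $x$ are good.
\end{proposition}

Near $x$ the model is a relative curve over a larger DVR. Semistable reduction
for that curve requires an extension of the larger DVR, whereas we may only
extend $R$. So we will work with a quotient of a semistable curve, and repair
it at the images of the nodes.

\subsection{Nodes}
Let $W$ be either a DVR dominating $R$, or a \defn{Gauss ring}, by which we
mean the localization of $\ol R[\mu_1,\dots,\mu_{n-1}]$ at the prime generated
by the maximal ideal of $\ol R$. A Gauss ring is a union of DVRs, and in both
cases $\val$ extends to $W$ with rational values.

A \defn{node ring} over $W$ is a local ring $B$ essentially \'etale over the
local ring of $W[u,v]/(uv-a)$ at $(\fm_W,u,v)$, where $0\ne a\in\fm_W$. A
\defn{monomial} is a unit of $B$ times $cu^j$, with $c\in(\Frac W)^*$ and
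$j\in\mathbb Z$. If $c\in W$ and $0<\val c<\val a$, the blow-up of $(u,c)$ is
the \defn{subdivision} at $\val c$. It inserts a $\bP^1$ with a node ring at
each end, and is smooth over $W$ along the rest of this $\bP^1$. When $W$ is a
DVR, we enlarge it as needed so that the values at which we subdivide are
attained.

\begin{lemma}\label{lem:nodes}
Let $B$ be a node ring.
\begin{enumerate}
\item The units of $B[1/t]$ are the monomials.
\item The normalized blow-up of an ideal generated by two monomials is trivial
or a subdivision.
\item For $0\ne f\in\Frac B$ there is a finite set of values such that, at
every node of a subdivision including these values, $f$ is a monomial and one
of $f$, $1/f$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat DVRs $W$. A divisor supported on the two branches is
Cartier only if its two multiplicities are congruent modulo the order of $a$
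in $W$, and then it is the divisor of a monomial. This gives (1). The ideal in
(2) is principal or isomorphic to some $(u^j,c^j)$ with $j>0$, and the latter
has the same normalized blow-up as $(u,c)$.

For (3), the horizontal zeros and poles of $f$ have finitely many branches at
the node, and $u$ has a rational value on each. After we subdivide at these
values, the branches miss the nodes, so (1) applies at each node. One more
subdivision at each node makes $f$ or $1/f$ regular, by (2).
\end{proof}

We will recognize nodes by means of the next theorem.

\begin{theorem}[{Knaf--Kuhlmann, \cite[Thm.~3.4]{KK}}]\label{thm:KK}
Let $E/\ol K$ be a function field of transcendence degree $n$, and $O$ a
valuation ring of $E$ dominating $\ol R$. Suppose that its residue field has
transcendence degree $\ge n-1$ over $k$, and that its value group is strictly
larger than that of $\ol K$. Then there are $\mu_1,\dots,\mu_{n-1}\in O$ with
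algebraically independent residues, and $\zeta\in E^*$ with
$\val\zeta\notin\val\ol K^*$, such that $O$ is essentially \'etale over
$O\cap\ol K(\mu,\zeta)$.
\end{theorem}

The hypotheses in \cite{KK} on defect, separability and torsion hold because
$\ol K$ is algebraically closed. The conclusion there is that $E$ lies in the
absolute inertia field of $\ol K(\mu,\zeta)$, which gives the form above by
\cite[Ch.~X]{Ra}.

\begin{corollary}\label{cor:KK}
Suppose in addition that every $f\in E$ has $t^mf\in O$ for some $m$. Then $O$
is a filtered union of node rings over a Gauss ring, each dominated by $O$.
\end{corollary}

\begin{proof}
The ring $W=O\cap\ol K(\mu)$ is a Gauss ring. By the extra hypothesis there
are $b,c\in\ol K^*$ with $\val b<\val\zeta<\val c$. Each such pair gives a
node ring $N_{b,c}$, the local ring of $W[\zeta/b,c/\zeta]$ at the origin,
which is dominated by $O$.

A nonzero polynomial in $\zeta$ over $\Frac W$ has a unique term of least
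value. If the interval $[\val b,\val c]$ is small enough, the ratios of the
other terms to this one lie in the maximal ideal of $N_{b,c}$, and the
polynomial is a monomial in $N_{b,c}$. Likewise a monomial lying in $O$ lies
in $N_{b,c}$ for a small enough interval. So $O\cap\ol K(\mu,\zeta)$ is the
filtered union of the $N_{b,c}$.

The essentially \'etale algebra $O$ descends to essentially \'etale local
algebras over all large enough $N_{b,c}$, and is their colimit. These algebras
are normal domains, algebraic over $N_{b,c}$, so they inject into $O$.
\end{proof}

\subsection{A semistable cover}
Let $A=\cO_{\cX,x}$ and $\Phi=\Frac A$.

\begin{lemma}\label{lem:cover}
After a base change, there are a saturated modification $\cY\to\cX$ centered
in $\ol{\{x\}}$ and a finite normal extension $\Phi'/\Phi$ with the following
properties. Let $Y=\cY\times_\cX\Spec A$, and let $Y'$ be its normalization in
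$\Phi'$.
\begin{enumerate}
\item $Y'$ is a localization of a semistable curve with smooth generic fiber,
over a semilocal Dedekind domain $\Lambda'\supset R$ whose maximal ideals
contain $t$.
\item The components of the special fiber of $Y'$ can be colored black and
white, invariantly under $G=\Aut(\Phi'/\Phi)$, so that the two branches at
each node have different colors.
\end{enumerate}
Both properties persist under base change.
\end{lemma}

\begin{proof}
Lift a transcendence basis of $k(x)/k$ to
$\lambda_1,\dots,\lambda_{n-1}\in A$. Then $A$ dominates the excellent DVR
$\Lambda=R[\lambda]_{(t)}$, and is a local ring of a normal flat projective
$\Lambda$-curve $\cC$.

Let $F'$ be a large finite normal extension of $K(\lambda)$, let $\Lambda'$ be
the normalization of $\Lambda$ in $F'$, and let $\Phi'=\Phi F'$. We may assume
that $\Phi'$ is the function field of a smooth, projective, geometrically
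connected curve over $F'$. The normalization $\cC'$ of $\cC$ in $\Phi'$ is a
model of this curve over $\Lambda'$. By \cite[Thm.~2.3]{Liu}, after a finite
extension of $F'$ there is a unique smallest semistable model dominating
$\cC'$, and its formation commutes with further extensions. So we may assume
that it exists over $F'$, and then $G$ acts on it by uniqueness.

Enlarging $F'$ again, we may assume that each node has the form $uv=c^2$
\'etale locally. Blow up the ideals $(u,v,c)$, which are intrinsic. This
inserts one smooth rational curve at each node. Color the old components black
and the new ones white, and let $Y'$ be the restriction of the result to
$\Spec A$.

We now descend $Y'$. Let $A'$ be the normalization of $A$ in $\Phi'$. The
exceptional curves of $Y'\to\Spec A'$ are $\mathbb Q$-Cartier, with negative
definite intersection matrix, so they support a $G$-invariant ample divisor.
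Hence $Y'$ is the blow-up of a $G$-invariant ideal $I'\subset A'$ containing a
power of $\fm_x$. Put $\nu=[\Phi':\Phi]$. For $f\in I'$, the $i$th coefficient
$\sigma_i(f)$ of the characteristic polynomial of $f$ over $\Phi$ lies in
$A\cap (I')^i$. Let $I\subset A$ be generated by the elements
$\sigma_i(f)^{\nu!/i}$, for $f$ in a set of generators of $I'$ and
$1\le i\le\nu$. Then $IA'$ and $(I')^{\nu!}$ have the same integral closure.
So $I$ contains a power of $\fm_x$, and $Y'$ is the normalization in $\Phi'$
of the blow-up of $I$.

A base change $K_1/K$ replaces $\Phi'$ by $\Phi'K_1$, the group $G$ by a group
acting through $G$, and $Y'$ by its pullback to the normalization of
$\Lambda'$ in $F'K_1$. This pullback is again semistable, hence normal, and it
inherits the coloring. So (1) and (2) persist. To get $\cY$, extend $I$ to an
ideal sheaf trivial off $\ol{\{x\}}$, blow it up, and saturate.
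\end{proof}

Because the two branches at a node of $Y'$ lie on different components, the
coordinates $u,v$ can be chosen Zariski locally. So the local ring there is a
node ring.

\begin{proof}[Proof of Proposition \ref{prop:two}]
The group $G$ is transitive on each fiber of $Y'\to Y$. Call a point of $Y$ a
\defn{corner} if its preimages are nodes. There are finitely many corners, all
of codimension $2$ and over $x$. Let $y$ be any other point over $x$, and $y'$
a preimage. Every component of the special fiber through $y$ is the image of a
component through $y'$, and there is only one of those. So $y$ is good, by
Lemma \ref{lem:prepared}(2).

Now fix a corner $y$. On the semilocal scheme $Y'\times_Y\Spec\cO_y$, some
positive multiple of the sum of the black components is principal. Let
$\varphi\in\cO_y$ be the norm of a generator, and define $\psi$ in the same
way from the white components. At each node over $y$, the functions $\varphi$
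and $\psi$ are units times positive powers of the two coordinates.

For a finite set $\Gamma$ of pairs of positive integers, let $Y_\Gamma$ be the
saturated blow-up of $\Spec\cO_y$ along
$$ I_\Gamma=\prod_{(\alpha,\beta)\in\Gamma}(\varphi^\alpha,\psi^\beta). $$
This ideal contains a power of $\fm_y$, so $Y_\Gamma$ comes from a saturated
modification centered in $\ol{\{y\}}$. By Lemma \ref{lem:nodes}(2), the
normalization of $Y_\Gamma$ in $\Phi'$ is a subdivision of the nodes over $y$.
Any given rational value, at any of these nodes, is included once $\Gamma$ is
large. Let $\Sigma_\Gamma$ be the finite set of corners of $Y_\Gamma$. As
above, the other points of $Y_\Gamma$ are good. The sets $\Sigma_\Gamma$ are
unaffected by base change, and they form an inverse system.

Write $\ol\cO_z=\cO_z\otimes_R\ol R$ for the local rings after passing to
$\ol R$. They are normal local subrings of $E=\Phi\ol K$. Call
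$z\in\Sigma_\Gamma$ \defn{toric} if there are local inclusions
$$ \ol\cO_y\subset B\subset\ol\cO_z $$
with $B$ a node ring over a Gauss ring. A corner lying over a toric corner is
toric.

Toric corners are good. Indeed, $\varphi$ and $\psi$ divide a power of $t$, so
they are monomials in $B$, and the normalized blow-up of $I_\Gamma B$ is a
subdivision. By the universal property of normalized blow-ups, $\ol\cO_z$
dominates a local ring of this subdivision, which in turn dominates a local
ring of $Y_\Gamma\otimes\ol R$. The last ring must be $\ol\cO_z$, so all three
coincide. Hence the local ring of the special fiber at $z$ is a local ring of
a nodal curve over a field, and is Gorenstein.

We claim that for some $\Gamma$ all corners are toric. If not, the nontoric
corners form an inverse system of nonempty finite sets, and we can choose a
compatible family $(z_\Gamma)$ of them. Put $O=\bigcup_\Gamma\ol\cO_{z_\Gamma}$.
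Any $f\in E^*$ is defined after a finite base change. If it is regular at one
preimage of $z_\Gamma$, then it is regular at all the conjugate preimages, and
so at $z_\Gamma$ by normality. Thus Lemma \ref{lem:nodes}(3) shows that $O$ is
a valuation ring of $E$, and that $t^mf\in O$ for large $m$. The residue field
of $O$ contains $k(x)$, which has transcendence degree $n-1$. Finally, at each
node of each subdivision $\varphi$ is a monomial with nonzero exponent, so no
constant multiple of $\varphi$ is a unit in $O$.

Corollary \ref{cor:KK} therefore writes $O$ as a filtered union of node rings
$B$. These rings and $\ol\cO_y$ are localizations of finitely generated
$\ol R$-algebras, and all are dominated by $O$. So $\ol\cO_y$ lies in some
$B$, and that $B$ lies in some $\ol\cO_{z_\Gamma}$. Then $z_\Gamma$ is toric,
a contradiction. This proves the claim.

Choose such a $\Gamma$ for each corner of $Y$. No corner specializes to
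another, so the corresponding modifications can be made one after the other
without interfering over $x$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degeneration to a cone}
\label{sec:cone}

The first lemma says that a thin enough tube around a subscheme is a product
to any prescribed order, provided that the subscheme is a complete
intersection away from the divisor along which we dilate.

\begin{lemma}\label{lem:dilate}
Let $C$ be a Noetherian domain and $0\ne g\in C$. Suppose that
$h_1,\dots,h_r\in C$ form a regular sequence at each of their common zeros in
$\Spec C[1/g]$. Put $J=C\cap(h)C[1/g]$, and fix $\ell\ge1$. Then for $N\gg0$
the ring $D=C[z_1,\dots,z_r]$, where $z_i=h_i/g^N$, satisfies
$J\subset g^\ell D$, and $D/g^\ell D$ is the polynomial ring in the $z_i$ over
$C/(J,g^\ell)$.
\end{lemma}

\begin{proof}
Choose $a$ with $g^aJ\subset(h)$, and let $N\ge a+\ell$. Then
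$J\subset g^{N-a}D\subset g^\ell D$. It remains to show that a polynomial $P$
over $C$ with $P(z)=0$ has its coefficients in $(J,g^\ell)$.

Write $P=\sum P_m$ with $P_m$ homogeneous of degree $m$. Starting from
$Q_0=P_0$, we construct forms $Q_m\equiv P_m\pmod{g^{N-a}}$ of degree $m$ such
that
$$ Q_m(z)+\sum_{i>m}P_i(z)=0. $$
This equation puts $Q_m(h)$ in $(h)^{m+1}C[1/g]$. By regularity of the
sequence, the coefficients of $Q_m$ lie in $J$. So $g^aQ_m(h)=Q'(h)$ for a
form $Q'$ of degree $m+1$ over $C$, and we take $Q_{m+1}=P_{m+1}+g^{N-a}Q'$.
Every $Q_m$ has coefficients in $J$, which proves the assertion.
\end{proof}

\begin{proposition}\label{prop:cone}
Let $\cX$ be a prepared model, $\pi:\cY\to\cX$ a saturated modification, and
$w\in\cX_0$ any point. After a base change, there is a saturated modification
$\cY'\to\cX$, isomorphic to $\cY$ over $\cX\setminus\ol{\{w\}}$, in which
every point of codimension $\le2$ over $w$ is good.
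\end{proposition}

Note that $\cY'$ is not required to dominate $\cY$.

\begin{proof}
Let $A=\cO_{\cX,w}$ and $c=\dim A$, and put $Y=\cY\times_\cX\Spec A$. The
\emph{closed fiber} of an $A$-scheme will mean its fiber over $w$. A point
$\xi$ over $w$ on any modification has codimension $c-\trdeg k(\xi)/k(w)$.

If $c\le2$, there are finitely many bad points over $w$, all of codimension
$2$, and we apply Proposition \ref{prop:two} to each. So let $r=c-2\ge1$. We
may assume that the closed fiber of $Y$ has dimension $\ge r$, since otherwise
$\cY'=\cY$ will do.

\emph{Step 1: a surface section.}
Choose a very ample line bundle $L$ on $\cY$ whose restriction to $X$ comes
from $\cX$, and general sections $h_1,\dots,h_r$ of $L$. They cut out in $X$ a
smooth, geometrically connected variety of dimension $n-r=\delta(w)+1$. Its
closure $\cS\subset\cY$ is a model of it, and is prepared by adjunction. Put
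$S=\cS\times_\cX\Spec A$.

By Bertini's theorem, the scheme $\{h=0\}$ is smooth over $R$, of codimension
$r$, wherever $\cY$ is smooth. It meets the nonsmooth locus of $\cY$ in
dimension at most $n-1-r=\delta(w)$. A point $y\in Y$ off the closed fiber has
$\delta(y)>\delta(w)$. Hence, off the closed fiber, $S$ is smooth over $R$ and
is cut out in $Y$ by the regular sequence $h$.

Blow up $\cS$ along the ideal of $\ol{\{w\}}$ and saturate. The points over
$w$ have codimension $\le2$, and we apply Proposition \ref{prop:two} to the
finitely many bad ones. Let $S'\to S$ be the restriction of the result to
$\Spec A$. Let $\fm\subset A$ be the ideal generated by the maximal ideal that
$A$ had before these base changes. Then $S'$ is saturated, it is Gorenstein
along its closed fiber, and $\fm\cO_{S'}$ is invertible.

The morphism $S'\to S$ is an isomorphism off the closed fiber, and has a
relatively ample divisor supported in that fiber. Push forward a high multiple
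of this divisor, and multiply by a power of $\fm$. This exhibits $S'$ as the
blow-up of an ideal $\fa\subset\cO_S$ containing a power of $\fm$. Let
$\fb\subset\cO_Y$ be $\fm$ times the preimage of $\fa$, and let $\wt Y$ be the
blow-up of $Y$ along $\fb$. Both $\fm$ and $\fb$ become invertible on $\wt Y$,
and the strict transform of $S$ in $\wt Y$ is $S'$. Fix $\ell\ge2$ with
$\fm^{\ell-1}\cO_Y\subset\fb$.

\emph{Step 2: the new model.}
Choose $e$ so that $\fb L^{e-1}$ is globally generated on $Y$. For an integer
$N$ to be fixed below, define $A$-submodules of $H^0(Y,L^e)$ by
$$ V_0=\fm^{eN}\cdot H^0(Y,L)\cdot H^0(Y,\fb L^{e-1}),\qquad V=V_0+(h)^e, $$
where $(h)^e$ is spanned by the monomials of degree $e$ in the $h_i$. The
closure of the image of $Y$ under the linear system $V_0$, in a projective
space over $A$, is $\wt Y$. Let $Y^\flat$ be the closure of the image under
$V$.

The module $V$ contains $\fm^aH^0(Y,L)^e$ for large $a$. So it is the stalk at
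$w$ of a coherent subsheaf of $\pi_*L^e$ that contains $(\pi_*L)^e$ away from
$\ol{\{w\}}$. This extends $Y^\flat$ to a model $\cY^\flat\to\cX$ which agrees
with $\cY$ over $\cX\setminus\ol{\{w\}}$. It is a modification, because its
relatively ample sheaf $\cO(1)$ restricts on $X$ to $L^e$, which comes from
$\cX$. We let $\cY'$ be the saturation of $\cY^\flat$, using a base change
whose ramification index is divisible by $e$.

Let $U\subset Y^\flat$ be the open set where $V_0$ generates $\cO(1)$. The
part of the closed fiber outside $U$ lies in the Veronese image of
$\bP^{r-1}_{k(w)}$, so its points have codimension at least $c-(r-1)=3$. This
is the vertex of the cone. We need only examine the preimage $U'$ of $U$ in
the saturation.

\emph{Step 3: charts.}
Cover $\wt Y$ by finitely many affine sets $\Spec C$ on which $L$ is
trivialized and the ideals $\fm C=(g)$ and $\fb C=(b)$ are principal. Thus
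$g\mid b\mid g^{\ell-1}$. By Step 1, Lemma \ref{lem:dilate} applies to $C$,
$g$ and $h$, and its ideal $J$ is the ideal of $S'$. Fix $N$ large enough for
all the charts, and put $z_i=h_i/g^N$ and $D=C[z]$. Then
\begin{equation}\label{eq:tube}
D/g^\ell D=\big(C/(J,g^\ell)\big)[z_1,\dots,z_r],
\end{equation}
a polynomial ring. This remains true after the last base change.

The projection $U\to\wt Y$ is affine, and over $\Spec C$ it is given by the
ring
$$ C\big[(h)^e/g^{eN}b\big]=C\big[(z)^e/b\big]. $$
The $z_i$ are integral over this ring. So the corresponding chart of $U'$ is
the normalization of $\Spec D[(z)^e/b]$. It maps to $\Spec D$, isomorphically
where $g\ne0$.

\emph{Step 4: the canonical sheaf.}
Let $\xi\in U'$ lie over $w$, and let $p$ be its image in $\Spec D$. At $\xi$
the function $g$ vanishes, hence so do $b$ and all the $z_i$. By
\eqref{eq:tube}, we may then regard $p$ as a point of the closed fiber of
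$S'$, which is a curve over $k(w)$. There are two cases.

Suppose that $p$ is a generic point of this curve. Then $\cO_{S',p}$ is a DVR
with uniformizer $t$. So modulo $g^\ell D_p$, each of $g$ and $b$ is a unit
times a positive power of $t$. As $g^\ell$ is divisible by both $g^2$ and
$gb$, the same holds in $D_p$ itself. By our choice of base change, $b$ is a
unit times $t^{em}$ for some $m\ge1$. Now \eqref{eq:tube} gives
$$ D_p/tD_p=k(p)[z]_{(z)}. $$
Thus $\Spec D$ is smooth over $R$ at $p$, and the $z_i$ are part of a system
of \'etale coordinates. Over $D_p$, the normalization of $D[(z)^e/b]$ is
$D[z/t^m]$, which is again smooth. In particular $\xi$ is good. There is a
single prime divisor over $p$. Along it, $z_1$ vanishes to order $m$, and a
generator of $\Omega^n_{D/R}$ at $p$ vanishes to order $rm$.

Suppose instead that $p$ is a closed point of the curve. The fiber of
$\Spec D[(z)^e/b]$ over $p$ is closed in the affine cone over the Veronese
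image of $\bP^{r-1}_{k(p)}$. This cone is irreducible of dimension $r$. So
$\xi$ has codimension $\ge2$, and if the codimension is $2$, then $z_1^e/b$ is
a unit at $\xi$. Assume that this is so.

By \eqref{eq:tube} the ring $D_p/gD_p$ is Gorenstein, hence so is $D_p$. Let
$\theta$ be a rational $n$-form generating its dualizing sheaf over $R$. We
claim that $z_1^{-r}\theta$ has order zero along every prime divisor through
$\xi$. If $g$ does not vanish on the divisor, then at its generic point
$U'\to\Spec D$ is an isomorphism and $z_1$ is a unit. If $g$ vanishes on it,
its generic point falls under the first case, and the order is $rm-rm=0$. So
$z_1^{-r}\theta$ generates $\omega_{\cY'}$ at $\xi$.
\end{proof}

\begin{corollary}\label{cor:codim2}
After a base change, every model has a prepared saturated modification whose
bad locus has codimension $\ge3$.
\end{corollary}

\begin{proof}
We may assume that $\cX$ is prepared and saturated. For a saturated
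modification $\cY\to\cX$, let $T(\cY)\subset\cX_0$ be the finite set of images
of its bad points of codimension $2$. Apply Proposition \ref{prop:cone} to a
point $w\in T(\cY)$ with $\delta(w)$ maximal. This removes $w$ from the set,
and adds only proper specializations of $w$. So either the maximum of $\delta$
on the set drops, or the number of points attaining it does. After finitely
many steps the set is empty.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pencils}
\label{sec:pencils}

Let $\cX$ be a saturated model. We say that a saturated modification
$\rho:\cY\to\cX$ has \defn{width $\le j$} if its fibers have dimension
$\le j$, and each irreducible component of $\cY_0$ is generically smooth over
its reduced image. The identity has width $\le0$. Fix such a $\rho$, together
with the following data:
\begin{itemize}
\item a closed set $Z\subset\cX_0$ with $\dim Z\le n-2-j$, and its complement
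$U=\cX\setminus Z$;
\item line bundles $L_0,L_1$ on $\cX$, and a line bundle $G$ on $U$;
\item a section $s_1\in H^0(U,G\otimes L_1)$ whose zero set is the special
fiber $U_0$;
\item a general element $s_0$ of a finite $R$-submodule of
$H^0(U,G\otimes L_0)$ that defines an immersion of $U$ in a projective space.
\end{itemize}
Let $Q\to\cX$ be the $\bP^1$-bundle with homogeneous coordinates
$T_i\in H^0(Q,L_i\otimes\cO(1))$, $i=0,1$, and put $f=s_0T_1-s_1T_0$. Let
$\cW\subset\cY\times_\cX Q$ be the closure of the graph of $[s_0:s_1]$ on $X$,
and let $\cY^+$ be the normalization of $\cW$. It is a modification of $\cY$,
with relatively ample divisor $\{T_1=0\}$.

\begin{lemma}\label{lem:pencil}
\begin{enumerate}
\item Over $U$, the scheme $\cW$ is the Cartier divisor $\{f=0\}$. If $G$ is
trivial and the $s_i$ extend to $\cX$, this holds everywhere.
\item $\cY^+$ is saturated and has width $\le j+1$ over $\cX$. The map
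$\cY^+\to\cW$ is an isomorphism outside a closed set of dimension $\le n-1$.
\item If $\omega_\cY\otimes\rho^*G$ extends from $\rho^{-1}(U)$ to a line
bundle on $\cY$, then $\omega_{\cY^+}$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
The preimage of $Z$ has dimension $\le n-2$ in $\cY$, and $\le n-1$ in
$\cY\times_\cX Q$. In each component $E$ of $\cY_0$, choose a dense open set
$E^\circ$ along which $\cY$ is smooth over $R$, and which maps smoothly onto a
smooth locally closed subvariety of $U_0$. The complement $E\setminus E^\circ$
has finitely many components of dimension $n-1$. None of them lies over $Z$,
so the general section $s_0$ does not vanish identically on any of them.

Now apply Bertini's theorem on the images of the sets $E^\circ$. We find that
the scheme $\Delta=\{s_0=0\}\subset\rho^{-1}(U_0)$ is empty or of pure
dimension $n-1$, that it is generically reduced with generic points in the
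sets $E^\circ$, and that its components are generically smooth over their
images.

Over $U$, the special fiber of $\{f=0\}$ is $\{s_0T_1=0\}$. This is the union
of a section over $\rho^{-1}(U_0)$ and a $\bP^1$-bundle over $\Delta$, so it
is generically reduced of dimension $n$. On the other hand, $\{f=0\}$ is a
Cartier divisor in the normal scheme $\cY\times_\cX Q$. It has no embedded
components, and by the dimension count it has no component in the special
fiber. Hence it is flat over $R$, and equals $\cW$. When $f$ is defined
everywhere the same argument applies, as the part over $Z$ has dimension
$\le n-1$. This proves (1).

It follows that $\cW$ is smooth over $R$ at its points of codimension $\le1$.
These points lie over $U$, and over smooth points of $\cY$. Together with
Lemma \ref{lem:saturated}(2) and the description of the components, this gives
(2). On a neighborhood of these points, adjunction gives
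$$ \omega_{\cY^+}\cong\omega_\cY\otimes G\otimes L_0\otimes L_1\otimes\cO(1)
\otimes\omega_{Q/\cX}, $$
with pullbacks understood. Under the hypothesis of (3), the right side extends
to a line bundle on $\cY^+$. Reflexive sheaves that agree outside codimension
$2$ are isomorphic, so (3) follows.
\end{proof}

The first application is modeled on the fact that an anticanonical divisor in
a Cohen--Macaulay scheme is Gorenstein \cite[3.3.18]{BH}.

\begin{proposition}\label{prop:omega}
Let $\cX$ be a prepared saturated model whose bad locus has codimension
$\ge3$. Then $\cX$ has a saturated modification with invertible canonical
sheaf.
\end{proposition}

\begin{proof}
Take $\cY=\cX$ and $j=0$. Let $Z$ be the bad locus, so that $\dim Z\le n-2$,
and let $G=\omega_U^{-1}$. Let $L_1$ be a line bundle extending $\omega_X$.
Multiplying the identification $\omega_X=L_1|_X$ by a high power of $t$ gives
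a section $s_1$ with zero set $U_0$. Choose $L_0$ so ample that the global
sections of $\mathcal Hom(\omega_\cX,L_0)$ define an immersion of $U$. Now
apply Lemma \ref{lem:pencil}(2) and (3).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Depth}
\label{sec:depth}

We now apply Lemma \ref{lem:pencil} repeatedly. After $j$ steps the model is
finite over a bundle on $\cX$ with fiber $(\bP^1)^j$. We will arrange that the
image of its non-Cohen--Macaulay locus is a union of whole fibers. By
normality this image has dimension $\le n-2$, so the process has to stop.

For a projective $R$-scheme $\sigma:P\to\Spec R$, let
$\bD=R\mathcal Hom(-,\sigma^!R[1])$ be Grothendieck duality on the bounded
derived category of coherent sheaves \cite{RD}. It commutes with finite
pushforward. If $p$ is smooth of relative dimension $j$, then
$\bD p^*C=p^*\bD C\otimes\omega_p[j]$. Put $d=n+1$.

\begin{definition}
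A complex $M$ on $P$ is \defn{deep} if $H^i(\bD M)=0$ for $i>-d$.
\end{definition}

By local duality, this says that the local cohomology $H^i_y(M)$ vanishes for
all $y\in P$ and $i<d-\delta(y)$. It is one half of a perverse
$t$-structure in the sense of \cite{AB}. An extension of deep complexes is
deep. On a model $\cY$, the supports of the sheaves $H^i(\bD\cO_\cY)$ with
$i>-d$ make up the non-Cohen--Macaulay locus.

\begin{definition}
Given a smooth projective morphism $p:P\to\cX$, a complex on $P$ is
\defn{constant} if it is a finite direct sum of complexes $p^*C\otimes L$,
with $C$ a complex on $\cX$ and $L$ a line bundle on $P$.
\end{definition}

Shifts, truncations and duals of constant complexes are constant. The support
of a constant complex is a union of fibers of $p$.

\begin{proposition}\label{prop:depth}
A saturated model $\cX$ with invertible canonical sheaf has a saturated
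Gorenstein modification.
\end{proposition}

\begin{proof}
By a \emph{stage $j$} we mean the following data:
\begin{enumerate}
\item a saturated modification $\cY\to\cX$ of width $\le j$, with $\omega_\cY$
invertible;
\item a fiber product $p:P\to\cX$ of $j$ $\bP^1$-bundles, and a finite
$\cX$-morphism $\nu:\cY\to P$;
\item an exact triangle $N\to\cA\to M$ on $P$, where $\cA=\nu_*\cO_\cY$, the
complex $N$ is constant, and $M$ is deep.
\end{enumerate}
There is a stage $0$, with $\cY=P=\cX$, $N=\cO_\cX$ and $M=0$. We will show
that if the model $\cY$ of a stage $j$ is not Cohen--Macaulay, then $j\le n-2$
and there is a stage $j+1$. This proves the proposition.

\emph{Step 1: shrinking $N$.}
Put $N'=\bD\tau_{>-d}\bD N$. This complex is constant, and the natural map
$N'\to N$ has the deep cone $\bD\tau_{\le-d}\bD N$. By the octahedral axiom,
the cone of $N'\to\cA$ is deep. So we may replace $N$ by $N'$.

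Now $H^i(\bD N)$ is zero for $i\le-d$, and equals $H^i(\bD\cA)$ for $i>-d$
because $M$ is deep. Hence the support of $N$ is the image of the
non-Cohen--Macaulay locus of $\cY$. This locus lies in the special fiber, and
has dimension $\le n-2$ since $\cY$ is normal. As $N$ is constant, its support
is $p^{-1}(Z)$ for a nonempty closed set $Z\subset\cX_0$, and
$$ 0\le\dim Z\le n-2-j. $$

We also claim that $H^i(N)=0$ for $i\le1$. Take the least $i$ with
$H^i(N)\ne0$, and a generic point $y$ of the support of this sheaf. Then the
middle term of the exact sequence
$$ H^{i-1}_y(M)\to H^i_y(N)\to H^i_y(\cA) $$
is nonzero. Since $d-\delta(y)\ge3$, the outer terms vanish when $i\le1$: the
first because $M$ is deep, and the last because $\cY$ is normal. So $i\ge2$.

\emph{Step 2: a pencil that annihilates $N$.}
Write $N=\bigoplus p^*C_\alpha\otimes L_\alpha$. Let $I$ be the ideal of $Z$.
Choose $a$ so that $I^a$ annihilates the cohomology sheaves of all the
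$C_\alpha$, and $\ell$ so that these sheaves lie in $\ell$ consecutive
degrees. Choose a line bundle $L$ on $\cX$ such that $H^0(\cX,I^aL)$ defines
an immersion of $\cX\setminus Z$.

A map that is zero on cohomology, restricted to $\tau_{\le m}$ of its source,
factors through $\tau_{\le m-1}$ of its target. Consequently, multiplication
by a product of $\ell$ sections of $I^aL$ is zero as a map
$C_\alpha\to C_\alpha\otimes L^\ell$ in the derived category. The same holds
for multiplication by $t^{a\ell}$.

Apply Lemma \ref{lem:pencil} with $G$ and $L_1$ trivial, $L_0=L^\ell$ and
$s_1=t^{a\ell}$, taking $s_0$ general in the span of those $\ell$-fold
products. We get a saturated $\cY^+$ of width $\le j+1$, with invertible
canonical sheaf, and a finite map $\nu^+:\cY^+\to P^+=P\times_\cX Q$. It
remains to construct the triangle.

\emph{Step 3: the new triangle.}
Let $q:P^+\to P$ be the projection, and $F=L_0\otimes\cO(1)$. Pull the
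triangle back by $q$, and tensor it with the complex
$[F^{-1}\xrightarrow{f}\cO]$ in degrees $-1,0$. Call the result
$$ N_1\to\cA_1\to M_1. $$
By Lemma \ref{lem:pencil}(1), $\cA_1$ is a sheaf, the direct image of
$\cO_\cW$. The complex $M_1$ is deep: on the dual side, $q^*$ lowers degrees
by one and the two-term complex raises them by at most one. By Step 2,
multiplication by $f$ is zero on $q^*N$, so
$$ N_1\cong q^*N\oplus(q^*N\otimes F^{-1})[1]. $$
Thus $N_1$ is constant, has cohomology only in degrees $\ge1$, and has support
of dimension $\le n-1$.

The cohomology sequence now shows that $H^i(M_1)=0$ for $i<0$, and that
$\cB=H^0(M_1)$ fits in an exact sequence
$$ 0\to\cA_1\to\cB\to H^1(N_1)\to0. $$
It also shows that $M_1\to N_1[1]$ induces an isomorphism
$\tau_{\ge1}M_1\cong(\tau_{\ge2}N_1)[1]$. So there is an exact triangle
\begin{equation}\label{eq:triangle}
\tau_{\ge2}N_1\to\cB\to M_1,
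\end{equation}
whose first term is constant and whose last term is deep.

Finally, we identify $\cB$ with $\nu^+_*\cO_{\cY^+}$. If $\delta(y)\le n-1$,
then $H^0_y$ and $H^1_y$ vanish on both outer terms of \eqref{eq:triangle},
hence on $\cB$. They vanish on $\nu^+_*\cO_{\cY^+}$ too, as $\cY^+$ is normal.
By Lemma \ref{lem:pencil}(2), both sheaves agree with $\cA_1$ outside a closed
set of dimension $\le n-1$. Each is therefore the direct image of the
restriction of $\cA_1$ to the complement of this set. So \eqref{eq:triangle}
completes a stage $j+1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the model}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Under Assumption \ref{assume}, apply Corollary \ref{cor:codim2}, Proposition
\ref{prop:omega} and Proposition \ref{prop:depth}, in this order. The result
is a saturated Gorenstein modification. Its special fiber is reduced, and is
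Gorenstein because it is a Cartier divisor.

In general, choose a complete DVR $\wt R$ dominating $R$, with algebraically
closed residue field. After a finite extension of $\wt R$, the connected
components of the generic fiber are geometrically connected. The disjoint
union of their closures is a finite modification of $\cX\otimes\wt R$. The
components of relative dimension $0$ are copies of $\Spec\wt R$, and the
others satisfy Assumption \ref{assume}. So, after enlarging $\wt R$ again, the
required modification exists over $\wt R$.

It descends to a finitely generated $R$-subalgebra $B\subset\wt R$. That is,
there is a projective morphism $\cY_B\to\cX\otimes_RB$ with $\cY_B$ flat over
$B$, which is an isomorphism over $B\otimes_RK$, and which has a relatively
ample line bundle trivialized over $B\otimes_RK$. For a flat projective
family, the set of points of the base with geometrically reduced Gorenstein
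fiber is open. Here this set contains the image of the closed point of
$\Spec\wt R$. After inverting an element of $B$ that is a unit in $\wt R$, we
may assume that it is all of $\Spec B$.

The algebra $B$ is faithfully flat and of finite type over $R$, so it has a
quasi-finite faithfully flat quasi-section \cite[17.16.2]{EGA}. By the
Krull--Akizuki theorem there is then an $R$-homomorphism $B\to R'$, where $R'$
is a DVR dominating $R$ in a finite extension of $K$. Take
$\cY=\cY_B\otimes_BR'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
The scheme $\cX$ is smooth over $O$ away from finitely many primes. Apply
Theorem \ref{thm:main} at each of them, and let $K'$ be a finite normal
extension of $K$ containing all the resulting fields. The group $\Aut(K'/K)$
is transitive on the primes of $O'$ over a given prime of $O$. So by base
change and conjugation we get a suitable modification at every prime of $O'$
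where the fiber is not smooth. These modifications are isomorphisms on the
generic fiber, so they glue with the smooth part. The sum of their relatively
ample divisors is relatively ample on the result.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relation to semistable reduction}
\label{sec:further}

Our models depend on many choices, and they can be far from semistable.

\begin{example}
Return to the family of the Introduction, with $X$ an abelian surface. It is
smooth over $k[[t]]$ except at the vertex. There its canonical sheaf is
invertible, but it is not Cohen--Macaulay, because $H^1(X,\cO_X)\ne0$. Since
$n=2$, the proof of Proposition \ref{prop:depth} stops after one pencil. The
vertex is replaced by a curve, and the new components of the special fiber are
birational to $\bP^1$-bundles over curves in the cone. So we obtain a reduced
Gorenstein special fiber all of whose components are ruled, although the
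generic fiber is an abelian surface with good reduction.
\end{example}

Two natural steps toward semistability are not reached by our argument.

\begin{question}
Can the special fiber in Theorem \ref{thm:main} be made a reduced local
complete intersection?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} hold over a base of higher dimension, after an
alteration of the base? In characteristic $0$, families with reduced
Gorenstein fibers are provided by weak semistable reduction \cite{AbK}.
\end{question}

\end{document}
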